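\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ganz}{\overline{X}}
\newcommand{\rand}{\partial X}
\newcommand{\bs}{\mathcal{B}}
\newcommand{\reg}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem*{mainC}{Theorem C}
\newtheorem*{mainD}{Theorem D}

\title[Equidistribution and counting for groups with a contracting element]{Equidistribution and counting of orbit points\\ for groups with a contracting element}
\author{Claude}
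\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a group acting properly on a proper geodesic space, with finite critical exponent and with a strongly contracting element, and assume that $\Gamma$ is not virtually cyclic. We prove that the normalized distribution of orbit points at distance $R$ is asymptotically almost periodic in $R$. For rank one groups of Hadamard spaces this gives mixing, equidistribution and counting without geodesic completeness or any zero width hypothesis, and it covers arithmetic length spectrum. In general one cannot replace almost periodicity by convergence or periodicity, even for a cocompact action on a hyperbolic space with non-arithmetic length spectrum. We also obtain precise asymptotics for spheres in relatively hyperbolic groups, and Margulis' volume asymptotics for every Riemannian metric on a closed orientable surface of genus at least two.
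\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a proper geodesic metric space and $\Gamma$ a group acting properly on $X$ by isometries. For $x,y\in X$ we are interested in the \emph{orbit counting function}
\[ N_\Gamma(R)=\#\{\gamma\in\Gamma\colon d(x,\gamma y)\le R\}.\]
Its exponential growth rate is the \emph{critical exponent} $\delta=\delta_\Gamma$, which we always assume to be finite. The group is \emph{divergent} if $\sum_\gamma \e^{-\delta d(x,\gamma y)}=\infty$, and \emph{convergent} otherwise. Its length spectrum consists of the numbers $\ell(g)=\lim_n d(x,g^nx)/n$, $g\in\Gamma$, and is \emph{non-arithmetic} if it generates a dense subgroup of $\RR$. With $\ganz=X\cup\rand$ the horofunction compactification and $\DD$ the Dirac mass, the distribution of orbit points is recorded by the measures
\[ \nu^T_{x,y}=\delta\,\e^{-\delta T}\sum_{d(x,\gamma y)\le T}\DD_{\gamma y}\otimes\DD_{\gamma^{-1}x}\qquad\text{on }\ \ganz\times\ganz .\]

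Following G.~Margulis \cite{Mar}, T.~Roblin \cite{Rob} determined the limit of $\nu^T_{x,y}$ for CAT$(-1)$-spaces and non-arithmetic length spectrum. G.~Link \cite{Link}, building on work of R.~Ricks \cite{Ricks}, extended this to rank one groups of Hadamard spaces. She requires non-arithmetic length spectrum and a geodesic of zero width with end points in the limit set; the latter exists if $X$ is geodesically complete. Analogous results are known for Teichm\"uller space \cite{ABEM,GM}, Hilbert geometries \cite{BZ}, strongly hyperbolic metrics \cite{Can} and GPS systems \cite{BCZZ}. Each of these uses fine geometric or dynamical information to get a mixing flow.

A much weaker hypothesis is the existence of a (strongly) \emph{contracting element}; see Section~\ref{prelim}. Rank one isometries, pseudo-Anosov classes and loxodromic isometries of hyperbolic spaces are examples. In this generality W.~Yang \cite[Theorem~B]{Yang} proved $N_\Gamma(R)\le C\e^{\delta R}$, and a matching lower bound for statistically convex-cocompact (for instance cocompact) actions. R.~Coulon \cite{Cou2} proved the Hopf--Tsuji--Sullivan dichotomy. As far as we know, no precise asymptotics were available. Our goal is to provide them.

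We consider the measure
\[ \sigma=\sigma_{x,y}=\sum_{\gamma\in\Gamma}\e^{-\delta d(x,\gamma y)}\,\DD_{\gamma y}\otimes\DD_{\gamma^{-1}x}\otimes\DD_{d(x,\gamma y)}\qquad\text{on }\ \ganz\times\ganz\times\RR .\]
The image of a measure $\rho$ on this space under $t\mapsto t-T$ in the last coordinate is denoted $\rho^T$. We call $c\in\RR$ a \emph{shift} of $\Gamma$ if there are sequences $(\gamma_k)$, $(\gamma_k')$ leaving every finite subset of $\Gamma$ such that
\[ d(z,\gamma_k'z')-d(z,\gamma_kz')\to c\quad\text{for all }\ z,z'\in X.\]
Let $\Lambda_\Gamma<\RR$ be the group generated by the shifts.

\begin{mainA}
Assume that $\Gamma$ contains a contracting element and is not virtually cyclic, and let $x,y\in X$. There is a unique Radon measure $\omega$ on $\rand\times\rand\times\RR$ such that for every $\varphi\in C_c(\ganz\times\ganz\times\RR)$ the function $T\mapsto\omega^T(\varphi)$ is almost periodic and
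\[ \lim_{T\to\infty}\bigl(\sigma^T(\varphi)-\omega^T(\varphi)\bigr)=0.\]
Moreover:
\begin{itemize}
\item[(a)] Either $\omega=0$ and $\e^{-\delta R}N_\Gamma(R)\to0$, or $\omega\neq0$ and $\e^{-\delta R}N_\Gamma(R)$ lies between two positive constants for large $R$.
\item[(b)] The averages $\frac1T\int_0^T\nu^t_{x,y}\,\d t$ converge weakly to a measure $\nu_{x,y}$, which vanishes if and only if $\omega=0$.
\item[(c)] If $0<c\in\Lambda_\Gamma$, then $\omega^c=\omega$, and for all but countably many $t$ the sequence $(\nu_{x,y}^{t+kc})_{k\in\NN}$ converges weakly.
\item[(d)] If $\Lambda_\Gamma$ is dense, then $\nu^T_{x,y}\to\nu_{x,y}$ weakly. In particular $\e^{-\delta R}N_\Gamma(R)$ converges.
\end{itemize}
\end{mainA}

In a Hadamard space every translation length belongs to $\Lambda_\Gamma$, and we can identify the limit. Let $(\mu_x)$ be a $\delta$-dimensional conformal density and $m_\Gamma$ the associated weak Ricks' measure, which lives on parallel classes of rank one geodesics modulo $\Gamma$ (see Section~\ref{mixing}). We use the convention $1/\infty=0$.

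\begin{mainB}
Let $X$ be a proper Hadamard space and $\Gamma$ a discrete rank one group of isometries of $X$. Then $\nu_{x,y}=\mu_x\otimes\mu_y/\Vert m_\Gamma\Vert$ for all $x,y\in X$.
\begin{itemize}
\item[(a)] If the length spectrum is non-arithmetic or $m_\Gamma$ is infinite, then the geodesic flow is mixing for $m_\Gamma$, the measures $\nu^T_{x,y}$ converge weakly to $\nu_{x,y}$, and
\[ \lim_{R\to\infty}\delta\,\e^{-\delta R}N_\Gamma(R)=\mu_x(\rand)\mu_y(\rand)/\Vert m_\Gamma\Vert .\]
\item[(b)] If the length spectrum generates $c\ZZ$, $c>0$, then $\omega$ is $c$-periodic, and $(\nu_{x,y}^{t+kc})_{k\in\NN}$ converges weakly for all but countably many $t$.
\end{itemize}
\end{mainB}

For divergent groups satisfying Link's zero width hypothesis, $m_\Gamma$ is her Ricks' Bowen--Margulis measure \cite[Theorem~4.1]{Link}. So Theorem~B contains Theorems~A, B and C of \cite{Link}. It removes geodesic completeness and zero width from all three, and non-arithmeticity from the case of infinite measure.

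One would now expect that non-arithmetic length spectrum forces convergence in Theorem~A as well. This is false, and even periodicity fails.

\begin{mainC}
The group $\Gamma=\ZZ/2*\ZZ/2*\ZZ/2$ acts properly and cocompactly on a proper geodesic Gromov hyperbolic space with non-arithmetic length spectrum, in such a way that for some $x=y$ the function $n(R)=\e^{-\delta R}N_\Gamma(R)$ satisfies
\[ \limsup_{R\to\infty}|n(R+p)-n(R)|>0\quad\text{for every }\ p>0.\]
\end{mainC}

Finally we give two applications.

\begin{mainD}
\begin{itemize}
\item[(a)] Let $\Gamma$ be a finitely generated group which is not virtually cyclic and has a contracting element for its action on a given Cayley graph. Then there are $p\in\NN$ and constants $c_0,\dots,c_{p-1}\ge1$ such that the number of elements of word length $n$ is asymptotic to $c_{n\bmod p}\,\e^{\delta n}$.
\item[(b)] Let $X$ be the universal cover of a closed orientable surface of genus at least two with an arbitrary smooth Riemannian metric. Then for every $x\in X$ the volume of the ball of radius $R$ about $x$ is asymptotic to $c(x)\e^{\delta R}$ for some $c(x)>0$.
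\end{itemize}
\end{mainD}

Part (a) applies to every finite generating set of a non-elementary relatively hyperbolic group, where estimates up to multiplicative constants were known (see \cite{Yang}). Results of type (b) were known in the absence of conjugate points; see \cite{Mar,PW,Wu}.

Our proof of Theorem~A does not use a flow. As in S.~Lalley's work \cite{Lal} it rests on renewal theory. The Markov chain we obtain moves by maps which do not expand distances but need not contract them. So the contraction used in renewal theorems such as H.~Kesten's \cite{Kes} is missing, and this is the source of almost periodicity. We obtain no error terms, and in Theorem~B\,(b) we compute only the mean of the periodic limit.

The paper is organized as follows. Section~\ref{prelim} collects facts about contracting elements. In Section~\ref{halfspaces} we construct a family of nested half-spaces, which leads to the renewal theorem of Section~\ref{renewal}. Theorem~A is proved in Section~\ref{equi}, Theorem~B in Section~\ref{mixing}, and Theorems~C and D in Section~\ref{counting}.

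\section{Preliminaries on contracting elements}\label{prelim}

We fix $o\in X$ and write $|g|=d(o,go)$. The function $\bs_z(x,y)=d(x,z)-d(y,z)$ extends continuously to $z\in\ganz$, and these functions separate the points of the compact space $\ganz$. The letter $C$ denotes positive constants which may change from line to line, and $a\asymp b$ means $C^{-1}b\le a\le Cb$.

A continuous function on $\RR$ is \emph{almost periodic} if for every $\varepsilon>0$ the set of translations which change it by at most $\varepsilon$ meets every interval of some fixed length. Such functions form a uniformly closed vector space, have a mean value, and satisfy $\sup|p|=\limsup_{T\to\infty}|p(T)|$. A non-negative one which is not identically zero has integral bounded away from zero over all intervals of some fixed length.

A closed set $A\subset X$ is \emph{$\alpha$-contracting} if every geodesic segment at distance at least $\alpha$ from $A$ has nearest point projection to $A$ of diameter at most $\alpha$. An element $g$ is \emph{contracting} if $n\mapsto g^no$ is a quasi-isometric embedding with contracting image. We use the following facts from \cite[Section~2]{Cou1}, \cite[Section~2]{Cou2} and \cite[Lemma~2.11]{Yang}.
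\begin{itemize}
\item[(C1)] A closed set at finite Hausdorff distance from a contracting set is contracting. The projections of single points to it have uniformly bounded diameter.
\item[(C2)] Let $p,q$ be projections of $x,y$ to an $\alpha$-contracting set $A$ with $d(p,q)>\alpha$. Then $d(x,y)\ge d(x,p)+d(p,q)+d(q,y)-8\alpha$. Every geodesic from $x$ to $y$ has a subsegment in the $5\alpha/2$-neighborhood of $A$ whose end points are $2\alpha$-close to $p$ and $q$.
\item[(C3)] If $g\in\Gamma$ is contracting, the elements of $\Gamma$ which move $\langle g\rangle o$ a finite Hausdorff distance form a virtually cyclic group $E$. The projections of the sets $\gamma Eo$, $\gamma\notin E$, to $Eo$ have uniformly bounded diameter.
\end{itemize}

Until the end of Section~\ref{equi} we assume the hypotheses of Theorem~A. Then $\Gamma$ contains a non-abelian free group, so $\delta>0$. We fix $E$ as in (C3), set $A=Eo$ and call the sets $\gamma A$ \emph{axes}. Notice that $\gamma A=A$ if and only if $\gamma\in E$.

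The group $E$ acts properly on $\RR$ by isometries, the translations being exactly those by integers. Let $h\in E$ act as translation by $1$. We choose the origin of $\RR$ to be fixed by the finite stabilizer of $o$ in $E$. Then $eo\mapsto e\cdot0$ is an $E$-equivariant quasi-isometry $A\to\RR$. If $Z$ is a point or an axis other than $A$, we project $Z$ to $A$, map the result to $\RR$, and let $\pi(Z)$ be the midpoint of the smallest interval containing the image. Then $\pi(o)=0$ and $\pi(eZ)=e\cdot\pi(Z)$ for $e\in E$. For an axis $Y=gA$ the pseudo-distance
\[ d_Y(Z,Z')=|\pi(g^{-1}Z)-\pi(g^{-1}Z')| \]
is therefore independent of the choice of $g$.

\begin{lemma}\label{proj}
There are $\theta\in\NN$ and a closed ball $B$ centered at $o$ with the following properties.
\begin{itemize}
\item[(a)] If $\pi(x)\le0\le\pi(y)$ and $\pi(y)-\pi(x)>\theta$, then every geodesic from $x$ to $y$ meets $B$.
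\item[(b)] Let $Y\ne Y'$ be axes and $Z$ a point or a third axis. If $d_Y(Y',Z)>\theta$, then $d(Z,Y)<d(Z,Y')$. In particular
\begin{equation}\label{behr}
\min\{d_Y(Y',Z),\,d_{Y'}(Y,Z)\}\le\theta .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $A$ be $\alpha$-contracting and $\theta$ large. In (a), the subsegment given by (C2) is tracked by points of $A$ whose coordinates move in bounded steps from about $\pi(x)$ to about $\pi(y)$. So it comes within bounded distance of $o$. In (b), the projections to $Y$ of any $z\in Z$ and $y'\in Y'$ are at least $8\alpha+1$ apart by (C1) and (C3). Hence $d(z,y')\ge d(z,Y)+1$ by (C2).
\end{proof}

\section{Nested half-spaces}\label{halfspaces}

Translates of the sets $\{\pi\ge n\}$ are nested only up to a bounded error. We first remove this error. The idea of making projections exactly consistent is due to Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}; we give a direct proof of the version we need.

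For an axis $Y\neq A$ we define the shadows
\[ \OO_Y=\{z\in X\colon d_Y(A,z)>4\theta\}\subset\widehat\OO_Y=\{z\in X\colon d_Y(A,z)>2\theta\}.\]
Let $\approx$ be the smallest equivalence relation on $X$ for which every $\OO_Y$ lies in one class. It is $E$-invariant.

\begin{lemma}\label{nodrift}
If $z\approx z'$, then $|\pi(z)-\pi(z')|\le2\theta$.
\end{lemma}

\begin{proof}
Let $Y\ne Y'$ be axes other than $A$ with $d(A,Y)\le d(A,Y')$. We claim that
\begin{equation}\label{absorb}
\widehat\OO_{Y'}\cap\OO_Y\ne\emptyset\quad\Longrightarrow\quad\widehat\OO_{Y'}\subset\widehat\OO_Y .
\end{equation}
Indeed, $d_{Y'}(A,Y)\le\theta$ by Lemma~\ref{proj}\,(b). So every $z\in\widehat\OO_{Y'}$ satisfies $d_{Y'}(Y,z)>\theta$, and hence $d_Y(Y',z)\le\theta$. Thus $\widehat\OO_{Y'}$ has $d_Y$-diameter at most $2\theta$, which gives \eqref{absorb}.

Now take a finite family of shadows $\OO_Y$ with connected intersection graph, and let $Y_0$ be one of its axes nearest to $A$. We show by induction on the size of the family that its union lies in $\widehat\OO_{Y_0}$. After deleting $Y_0$, the union of each component meets $\OO_{Y_0}$. By induction it lies in $\widehat\OO_{Y'}$ for one of its axes $Y'$, so it lies in $\widehat\OO_{Y_0}$ by \eqref{absorb}. Finally, $|\pi-\pi(Y_0)|\le\theta$ on $\widehat\OO_{Y_0}$ by \eqref{behr}.
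\end{proof}

Let $H^\pm$ be the union of the classes of $\approx$ which meet $\{\pm\pi\ge10\theta\}$. Then
\[ \{\pm\pi\ge10\theta\}\subset H^\pm\subset\{\pm\pi\ge8\theta\},\qquad o^\pm:=h^{\pm10\theta}o\in H^\pm .\]
We consider the monoid
\[ M=\{g\in\Gamma\colon gH^+\subset H^+\ \text{ and }\ g^{-1}H^-\subset H^-\}.\]

\begin{proposition}\label{nested}
If $H^-\cap gH^-\neq\emptyset$ and $H^+\cap gH^+\ne\emptyset$, then $g\in M$ or $g^{-1}\in M$. The set $M\cap E$ consists of the elements acting on $\RR$ as non-negative translations, and every $g\in M\setminus E$ satisfies
\begin{equation}\label{strong}
g\{\pi\ge0\}\subset H^+,\qquad g^{-1}\{\pi\le0\}\subset H^- .
\end{equation}
In particular $F=M\cap M^{-1}$ is a finite group.
\end{proposition}

\begin{proof}
Choose $z^\pm\in H^\pm\cap gH^\pm$. If $g\in E$, then $\pi(z^-)<\pi(z^+)$ and $\pi(g^{-1}z^-)<\pi(g^{-1}z^+)$ show that $g$ acts as a translation. By invariance of $\approx$ the non-negative translations belong to $M$. The negative ones do not, since $\pi$ is bounded below on $H^+$.

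Let $g\notin E$ and $Y=gA$. Each of $z^\pm$ satisfies $d_A(Y,\cdot)\le\theta$ or $d_Y(A,\cdot)\le\theta$. They cannot satisfy the same inequality, as they are $16\theta$ apart for both $d_A$ and $d_Y$. Replacing $(g,z^\pm)$ by $(g^{-1},g^{-1}z^\pm)$ if necessary, we may assume $d_A(Y,z^+)\le\theta$ and $d_Y(A,z^-)\le\theta$. Then $\pi(gA)\ge7\theta$ and $\pi(g^{-1}A)\le-7\theta$. So $g\{\pi\ge0\}$ is contained in $\OO_{gA}$ and contains $z^+\in H^+$. Hence it lies in $H^+$. In the same way $g^{-1}\{\pi\le0\}\subset\OO_{g^{-1}A}$ contains $g^{-1}z^-$ and lies in $H^-$.

Thus \eqref{strong} holds for $g$ or for $g^{-1}$, and this element belongs to $M$. If $g\in M$, it cannot hold for $g^{-1}$, since otherwise $o\in gH^+\subset H^+$. It also follows that $F$ is the kernel of the action of $E$ on $\RR$.
\end{proof}

Every geodesic from $H^-$ to $H^+$ meets $B$. Hence for $z^\pm\in H^\pm$ and $w,w'\in M$
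\begin{gather}
d(z^-,z^+)=\min_{b\in B}\bigl(d(z^-,b)+d(b,z^+)\bigr)\ge d(z^-,o)+d(o,z^+)-C,\label{gate}\\
|w|+|w'|-C\le|ww'|\le|w|+|w'|;\label{additive}
\end{gather}
for the second line take $z^-=w^{-1}o^-$ and $z^+=w'o^+$. A geodesic from $z^-$ to $wz^+$ meets both $B$ and $wB$. Since $d(z^-,wo)\ge d(z^-,o)+|w|-C$, there is $R_0>\max_{g\in F}|g|$ such that it does so in this order if $|w|\ge R_0$. In that case
\begin{equation}\label{twogates}
d(z^-,wz^+)=\min_{b,b'\in B}\bigl(d(z^-,b)+d(b,wb')+d(b',z^+)\bigr).
\end{equation}

We call the cosets $gF$ \emph{walls} and order them by $gF\le g'F$ if $g^{-1}g'\in M$. The wall $gF$ \emph{separates} $Q$ from $Q'$ if $Q\subset gH^-$ and $Q'\subset gH^+$. The walls separating one non-empty set from another form a finite chain. Indeed, they are comparable by Proposition~\ref{nested}, and the balls $gB$ all meet one geodesic segment.

For $w\in M$ the walls between $F$ and $wF$ separate $o^-$ from $wo^+$, so they form a chain $F=g_0F<\dots<g_nF=wF$. We call $n$ the \emph{depth} of $w$ and write $w\in M_n$. Every wall between $F$ and $ww'F$ is comparable with $wF$. So depth is additive, and multiplication $M_n\times M_k\to M_{n+k}$ is onto and $\#F$-to-one.

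The next statement is a form of Yang's extension lemma \cite{Yang}.

\begin{lemma}\label{extension}
There is a finite set $S\subset\Gamma$ such that for all $\gamma,\gamma'\in\Gamma$ there are $u,v\in S$ with $u\gamma v\in M$ and $u\gamma'v\in M$.
\end{lemma}

\begin{proof}
Choose five distinct axes $Y_i=b_iA$, and $L\in\NN$ with $d_{Y_i}(Y_j,b_io)\le L-\theta$ for $i\neq j$. Call $i$ \emph{bad} for an axis $Z$ if $Z=Y_i$ or $d_{Y_i}(Z,b_io)>L$. By \eqref{behr} and the choice of $L$, at most one index is bad for $Z$. So among the $25$ pairs $(i,j)$ there are at most $10$ for which $i$ is bad for $\gamma Y_j$ or $j$ is bad for $\gamma^{-1}Y_i$. The same holds for $\gamma'$, and we pick a pair which is excluded by neither.

Then $g=b_i^{-1}\gamma b_j\notin E$ and $|\pi(g^{\pm1}A)|\le L$. With $N=L+11\theta$, the element $w=h^Ngh^N$ satisfies $\pi(wA)\ge11\theta$ and $\pi(w^{-1}A)\le-11\theta$. For $z\in wH^+$ we get $d_{wA}(A,z)>\theta$, so $\pi(z)\ge10\theta$ by \eqref{behr}. Thus $wH^+\subset H^+$, and symmetrically $w^{-1}H^-\subset H^-$. The same argument applies to $\gamma'$, so $u=h^Nb_i^{-1}$ and $v=b_jh^N$ work.
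\end{proof}

The resulting map $\gamma\mapsto u\gamma v$ from $\Gamma$ to $M$ is at most $(\#S)^2$-to-one and changes $|\cdot|$ by a bounded amount.

\begin{lemma}\label{sums}
We have $\sum_{w\in M_n}\e^{-\delta|w|}\le\#F$ for all $n\ge1$. If $\Gamma$ is divergent, these sums are bounded away from zero.
\end{lemma}

\begin{proof}
Set $Z_n(s)=(\#F)^{-1}\sum_{w\in M_n}\e^{-s|w|}$. By \eqref{additive} we have $Z_nZ_k\le Z_{n+k}\le\e^{sC}Z_nZ_k$. For $s>\delta$ the series $\sum_nZ_n(s)$ converges, which forces $Z_n(s)<1$. Letting $s\searrow\delta$ gives the first claim. If $\e^{\delta C}Z_n(\delta)<1$ for some $n\ge1$, then $\sum_kZ_k(\delta)<\infty$, and $\Gamma$ is convergent by Lemma~\ref{extension}.
\end{proof}

\begin{lemma}\label{unseparated}
Let $Q\subset X$ be bounded and non-empty.
\begin{itemize}
\item[(a)] Every $w\in M$ of sufficiently large depth satisfies $w^{\pm1}Q\subset H^\pm$.
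\item[(b)] The set $U$ of all $\gamma\in\Gamma$ such that no wall separates $Q$ from $\gamma Q$ satisfies $\sum_{\gamma\in U}\e^{-\delta|\gamma|}<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Proposition~\ref{nested}, all but finitely many $g\in M$ satisfy $g\{\pi\ge0\}\subset H^+$. If $g'\in M$ and $\pi(g'q)<0$ for some $q\in Q$, then a geodesic from $g'q$ to $g'o^+$ meets $B$, which bounds $|g'|$. So all but finitely many $g'\in M$ satisfy $g'Q\subset\{\pi\ge0\}$. An element of large depth is a product $gg'$ of two elements of large depth, and these are not exceptional. The argument for $w^{-1}$ is symmetric.

(b) Let $J$ be a depth from which on (a) holds for $SQ\cup S^{-1}Q$. Suppose that $u\gamma v\in M$, with $u,v\in S$, has depth at least $2J$. Write it as $w_1w_2$ with both factors of depth at least $J$. Then $u^{-1}w_1F$ separates $Q$ from $\gamma Q$. So Lemma~\ref{extension} maps $U$ into $\bigcup_{n<2J}M_n$, and Lemma~\ref{sums} applies.
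\end{proof}

\section{A renewal theorem}\label{renewal}

In this section $\Gamma$ is divergent. We fix $x,y\in X$ and a closed ball $Q$ centered at $o$ containing $x$, $y$ and $o^\pm$, and we set
\[ \Gamma^+=\{\gamma\in\Gamma\colon\gamma Q\subset H^+\},\qquad\Gamma^-=\{g\in\Gamma\colon g^{-1}Q\subset H^-\}.\]
For $g\in\Gamma^-$ define $f_g\colon Q\times H^+\to\RR$ by $f_g(q,z)=d(q,gz)$. Let $\FF$ be the closure, for the uniform distance, of the set of functions $f_g+c$ with $g\in\Gamma^-$ and $c\in\RR$. The monoid $M$ acts on $\FF$ by $(fw)(q,z)=f(q,wz)$, so that $f_gw=f_{gw}$. This action is by $1$-Lipschitz maps and commutes with adding constants.

The \emph{height} of $f$ is $\tau(f)=-f(o,o^+)$. By \eqref{gate} we have, uniformly,
\begin{equation}\label{height}
f(q,z)=d(o,z)-\tau(f)+O(1),\qquad\tau(fw)=\tau(f)-|w|+O(1).
\end{equation}
Also by \eqref{gate}, the distance between $f_g+c$ and $f_{g'}+c'$ is at most the uniform distance between the functions $d(q,gb)+c$ and $d(q,g'b)+c'$ on $Q\times B$. By the Arzel\`a--Ascoli theorem the sets $\{|\tau|\le L\}\subset\FF$ are therefore compact.

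\begin{lemma}\label{eigen}
There is a function $\psi\asymp\e^{\delta\tau}$ on $\FF$ such that $\ln\psi$ is $\delta$-Lipschitz, $\psi(f-c)=\e^{\delta c}\psi(f)$ for $c\in\RR$, and $\sum_{a\in M_1}\psi(fa)=\#F\cdot\psi(f)$.
\end{lemma}

\begin{proof}
By \eqref{height} and Lemma~\ref{sums}, the functions $\psi_n(f)=\sum_{w\in M_n}\e^{-\delta f(o,wo^+)}$ have the first three properties uniformly in $n\ge1$. Moreover $\sum_{a\in M_1}\psi_n(fa)=\#F\cdot\psi_{n+1}(f)$. Let $\psi$ be a locally uniform limit of a subsequence of their Ces\`aro averages. The last identity follows by dominated convergence.
\end{proof}

We consider the Markov chain on $\FF$ which moves from $f$ to $fa$, $a\in M_1$, with probability $\psi(fa)/(\#F\,\psi(f))$. Let $P$ be its transition operator; it commutes with adding constants to $f$. We denote the successive steps by $a_1,a_2,\dots$ and set $w_0=1$, $w_n=a_1\cdots a_n$ and $f_n=fw_n$. For $n\geq1$ and $w\in M_n$, the probability that $w_n=w$ is
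\begin{equation}\label{law}
\frac{\psi(fw)}{\#F\,\psi(f)}\asymp\e^{-\delta|w|},
\end{equation}
uniformly in $f$, $n$ and $w$. Elements of bounded norm have bounded depth. So by \eqref{additive} and \eqref{height} we have:
\begin{itemize}
\item[$(*)$] Along any trajectory, the number of indices $n$ for which $|w_n|$, or $\tau(f_n)$, lies in a given interval of length $1$ is uniformly bounded.
\end{itemize}
For $j\in\ZZ$ and $s\in\RR$ we set
\[ W(j)=\sum_{w\in M,\ j\le|w|<j+1}\e^{-\delta|w|},\qquad\lambda(s)=\sum_{a\in M_1,\ |a|\ge s}\e^{-\delta|a|}.\]
We say that $\Gamma$ is \emph{positive recurrent} if $\sum_{j\ge0}\lambda(j)<\infty$; compare the criterion of Pit and Schapira \cite{PS}. By \eqref{law} and $(*)$ the function $W$ is bounded. With Lemma~\ref{extension} we recover Yang's upper bound in the form
\begin{equation}\label{slab}
\sum_{\gamma\in\Gamma,\ t\le|\gamma|\le t+1}\e^{-\delta|\gamma|}\le C\sum_{|j-t|\le C}W(j)\le C\qquad(t\in\RR).
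\end{equation}

\begin{lemma}\label{passage}
For all integers $i\ge1$ we have
\[ \sum_{j\ge0}W(i-1-j)\lambda(j+1)\le C\quad\text{and}\quad\sum_{j\ge0}W(i-1-j)\lambda(j)\ge C^{-1}.\]
\end{lemma}

\begin{proof}
We count the indices $n$ with $|w_n|<i\le|w_n|+|a_{n+1}|$. Every trajectory has at least one, because $|w_n|\to\infty$. By \eqref{additive} all but the first satisfy $|w_n|\ge i-C$, so their number is bounded by $(*)$. By \eqref{law} their expected number is comparable to $\sum_{w\in M,\,|w|<i}\e^{-\delta|w|}\lambda(i-|w|)$. This sum lies between the two sums in the statement.
\end{proof}

The following lemma of Choquet--Deny type is the key step.

\begin{lemma}\label{harmonic}
Let $V\colon\FF\to\RR$ be bounded and uniformly continuous with $PV=V$. Then for every $f\in\FF$ the function $s\mapsto V(f+s)$ is almost periodic, and every shift of $\Gamma$ is a period of it.
\end{lemma}

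\begin{proof}
Let $\varrho$ be the modulus of continuity of $V$. Suppose that $w,w'\in M$ with $|w|,|w'|\ge R_0$ and $c\in\RR$ satisfy
\begin{equation}\label{close}
|d(b,w'b')-d(b,wb')-c|\le\varepsilon\quad\text{for all }\ b,b'\in B.
\end{equation}
We claim that
\begin{equation}\label{almostperiod}
|V(f+c)-V(f)|\le\varrho(\varepsilon)\quad\text{for all }\ f\in\FF .
\end{equation}
Since $V(f_n)$ is a bounded martingale, $\EE|V(f_{n+k})-V(f_n)|\to0$ for each $k$. Let $k$ be the depth of $w'$. Given $f_n$, the probability that $f_{n+k}=f_nw'$ is bounded below by \eqref{law}. Hence $\EE|V(f_nw')-V(f_n)|\to0$. The same argument for $V(\cdot+c)$ and $w$ gives $\EE|V(f_nw+c)-V(f_n+c)|\to0$. By \eqref{twogates} and \eqref{close} the points $f_nw'$ and $f_nw+c$ are $\varepsilon$-close. Therefore
\[ |V(f+c)-V(f)|=\lim_{n\to\infty}\bigl|\EE\bigl(V(f_n+c)-V(f_n)\bigr)\bigr|\le\varrho(\varepsilon).\]

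The functions $d(b,h^nb')-|h^n|$ form a relatively compact subset of $C(B\times B)$. So given $\varepsilon>0$ there are $n_1,\dots,n_r$ with $|h^{n_i}|\ge R_0$ such that for every large $n$ condition \eqref{close} holds for some $i$ with $w=h^{n_i}$, $w'=h^n$ and $c=|h^n|-|h^{n_i}|$. These numbers $c$ tend to infinity with bounded gaps, and \eqref{almostperiod} also holds for $-c$. This proves almost periodicity.

Let $c$ be a shift, given by $(\gamma_k)$ and $(\gamma'_k)$. The convergence in the definition is uniform on compact sets by equicontinuity. By Lemma~\ref{extension}, for any $\varepsilon>0$ and large $k$ condition \eqref{close} holds with $w=u\gamma_kv$ and $w'=u\gamma'_kv$ for some $u,v\in S$. Hence $c$ is a period.
\end{proof}

For $\gamma\in\Gamma$ we define $K_\gamma\in C(Q\times Q)$ by $K_\gamma(q,q')=d(q,\gamma q')$.

\begin{theorem}\label{renewalthm}
Let $\chi\colon C(Q\times Q)\to[0,\infty)$ be bounded and uniformly continuous, with $\chi(K)=0$ whenever $|K(x,y)|$ is sufficiently large. Then there is an almost periodic function $p_\chi$ such that
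\[ \e^{-\delta T}\sum_{\gamma\in\Gamma}\chi(K_\gamma-T)=p_\chi(T)+o(1)\qquad(T\to\infty).\]
Every shift of $\Gamma$ is a period of $p_\chi$. If $\Gamma$ is not positive recurrent, then $p_\chi=0$.
\end{theorem}

\begin{proof}
Let $U$ be the set from Lemma~\ref{unseparated}\,(b).

\emph{Step 1: The renewal equation.} For $f\in\FF$ set
\[ \Phi(f)=\sum_{\gamma\in\Gamma^+}\chi\bigl(f(\cdot,\gamma\,\cdot)|_{Q\times Q}\bigr),\qquad G=\Phi/\psi .\]
By \eqref{height} only elements with $|\gamma|=\tau(f)+O(1)$ contribute. So $G$ is bounded and uniformly continuous by \eqref{slab} and Lemma~\ref{eigen}.

The subsets $a\Gamma^+$ of $\Gamma^+$, $aF\in M_1/F$, are disjoint, because two walls separating $o^-$ from $\gamma Q$ are comparable. Their complement in $\Gamma^+$ is contained in $U$. Indeed, let $\gamma\in\Gamma^+$ and let $gF$ separate $Q$ from $\gamma Q$. Both $F$ and $gF$ separate $o^-$ from $\gamma Q$, and $gF\le F$ would give $o^+\in gH^-\subset H^-$. So $gF\ge aF$ for some $a\in M_1$, and $\gamma\in a\Gamma^+$. We conclude that
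\begin{equation}\label{reneq}
G=PG+G_0,\qquad0\le G_0(f)\le C\sum_{\gamma\in U,\ ||\gamma|-\tau(f)|\le C}\e^{-\delta|\gamma|}.
\end{equation}

Every sequence tending to infinity has a subsequence $(T_k)$ along which $G(\cdot-T_k)$ converges uniformly on the compact sets $\{|\tau|\le L\}$. The limit $V$ is non-negative, bounded and uniformly continuous. By \eqref{reneq} and dominated convergence it satisfies $PV=V$, so Lemma~\ref{harmonic} applies to it.

\emph{Step 2: The positive recurrent case.} Fix $(T_k)$ and $V$ as above and set $V_k=G-V(\cdot+T_k)$. Then $V_k-PV_k=G_0$ and $|V_k|\le C$. Start the chain at $f$ with $\tau(f)\ge T_k$, and let $n_*$ be the first time with $\tau(f_{n_*})<T_k$. This time is bounded for fixed $f$, so
\[ V_k(f)=\EE\,V_k(f_{n_*})+\EE\sum_{n<n_*}G_0(f_n).\]
We distinguish the steps according to the interval $[T_k+j,T_k+j+1)$ in which the height lies. By $(*)$, \eqref{height} and \eqref{law}, the probability that $\tau(f_{n_*})<T_k-L$ is at most $C\sum_{j\ge0}\lambda(j+L-C)$. Using $(*)$ and \eqref{reneq} for the second term, we get
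\[ \sup_{\tau\ge T_k}|V_k|\le\sup_{|\tau-T_k|\le L}|V_k|+C\sum_{j\ge0}\lambda(j+L-C)+C\sum_{\gamma\in U,\ |\gamma|\ge T_k-C}\e^{-\delta|\gamma|}.\]
Letting $k\to\infty$ and then $L\to\infty$ shows that the left-hand side tends to zero.

So for fixed $f$, the almost periodic functions $T\mapsto V(f-T+T_k)$ approximate $G(f-T)$ near $T=+\infty$ with an error which tends to zero as $k\to\infty$. They are therefore uniformly Cauchy on $\RR$. Their limit $p_f$ is almost periodic, has every shift as a period, and satisfies
\begin{equation}\label{limitG}
G(f-T)=p_f(T)+o(1).
\end{equation}

\emph{Step 3: The remaining case.} Assume $\sum_j\lambda(j)=\infty$ and fix $f$. By \eqref{slab} we have $G(f-T)\le C\sum_{|i-T|\le C}W(i)$, with constants depending on $f$. So Lemma~\ref{passage} gives
\[ \sum_{j\ge0}G(f-T+j)\lambda(j+1)\le C\quad\text{for all }\ T\in\RR.\]
Take $T=T_k-s$, let $k\to\infty$ and integrate over $s\in[0,1]$. This yields
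\[ \int_0^\infty V(f+s)\lambda(s+1)\,\d s<\infty.\]
The function $\lambda$ is non-increasing and not integrable, and $V(f+\cdot)$ is non-negative and almost periodic. Hence $V(f)=0$. As this holds for every limit $V$, we obtain \eqref{limitG} with $p_f=0$.

\emph{Step 4: Summation over the first wall.} Let $\Gamma_0^-$ be the set of $g\in\Gamma^-$ for which there is no $g'\in\Gamma^-$ with $g'F<gF$. A wall $gF$ is the smallest one separating $Q$ from $\gamma Q$ if and only if $g\in\Gamma_0^-$ and $\gamma\in g\Gamma^+$. Therefore
\[ \e^{-\delta T}\sum_{\gamma\in\Gamma}\chi(K_\gamma-T)=\e^{-\delta T}\sum_{\gamma\in U}\chi(K_\gamma-T)+\frac1{\#F}\sum_{g\in\Gamma_0^-}\psi(f_g)\,G(f_g-T).\]
The first term on the right tends to zero by Lemma~\ref{unseparated}.

We next check that $\Gamma_0^-\subset U$. Let $g\in\Gamma^-$ and let $g'F$ separate $Q$ from $gQ$. Both walls separate $Q$ from $go^+$, so they are comparable. If $gF\le g'F$, then $go^-\in g'H^-\cap g'H^+$, which is impossible. So $g'F<gF$ and $g\notin\Gamma_0^-$.

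The weights $\psi(f_g)\asymp\e^{-\delta|g|}$ are thus summable over $\Gamma^-_0$. By \eqref{limitG} and dominated convergence the theorem holds with the uniformly convergent series $p_\chi=(\#F)^{-1}\sum_{g\in\Gamma_0^-}\psi(f_g)p_{f_g}$.
\end{proof}

\section{Equidistribution}\label{equi}

\begin{proof}[Proof of Theorem~A]
The mass of $\sigma$ on the slabs $\ganz\times\ganz\times[t,t+1]$ is uniformly bounded. This follows from \eqref{slab} if $\Gamma$ is divergent. If $\Gamma$ is convergent, then $\sigma$ is finite and we take $\omega=0$.

Let $\Gamma$ be divergent. Consider test functions of the form
\[ \varphi(\xi,\eta,t)=\beta(t)\,\beta'\bigl((\bs_\xi(q_i,x))_i,(\bs_\eta(q_i,y))_i\bigr),\]
with finitely many points $q_i\in X$ and $\beta,\beta'$ non-negative, continuous and compactly supported. If $Q$ contains the $q_i$, then
\[ \bs_{\gamma y}(q_i,x)=K_\gamma(q_i,y)-K_\gamma(x,y),\qquad\bs_{\gamma^{-1}x}(q_i,y)=K_\gamma(x,q_i)-K_\gamma(x,y).\]
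So $\sigma^T(\varphi)$ has the form treated in Theorem~\ref{renewalthm}; the weight $\e^{-\delta(K_\gamma(x,y)-T)}$ is absorbed in $\chi$. By the Stone--Weierstra\ss{} theorem and the bound on slabs, for every $\varphi\in C_c(\ganz\times\ganz\times\RR)$ we get
\[ \sigma^T(\varphi)=p_\varphi(T)+o(1),\]
where $p_\varphi$ is almost periodic and $\Lambda_\Gamma$-invariant. The function $p_\varphi$ is unique. It therefore depends linearly and positively on $\varphi$, and translating $\varphi$ translates $p_\varphi$. So $\omega(\varphi)=p_\varphi(0)$ defines a $\Lambda_\Gamma$-invariant Radon measure with $\omega^T(\varphi)=p_\varphi(T)$. It lives on $\rand\times\rand\times\RR$ because the action is proper.

For $f\in C(\ganz\times\ganz)$ we have
\begin{equation}\label{cutoff}
\nu^T_{x,y}(f)=\delta\int_{\{t\le0\}}f(\xi,\eta)\,\e^{\delta t}\,\d\sigma^T(\xi,\eta,t).
\end{equation}
Thanks to the bound on slabs, the right-hand side passes to vague limits which give no mass to $\{t=0\}$.

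If $\Gamma$ is convergent or not positive recurrent, then $\omega=0$ and so $\nu_{x,y}^T\to0$. If $\Gamma$ is divergent and positive recurrent, Lemma~\ref{passage} and the boundedness of $W$ give $L$ such that $\sum_{j\le L}W(i-1-j)$ is bounded away from zero for $i\geq1$. Then $\omega\ne0$, and $N_\Gamma(R)\asymp\e^{\delta R}$ for large $R$. This proves (a).

The mean values of the functions $p_\varphi$ define a translation invariant measure $\overline\omega=\nu_{x,y}\otimes\d t$, which vanishes only if $\omega=0$. It is the vague limit of $\frac1T\int_0^T\sigma^t\,\d t$, so (b) follows from \eqref{cutoff}. If $0<c\in\Lambda_\Gamma$, then $\sigma^{t+kc}\to\omega^t$, and $\omega$ charges only countably many levels. This gives (c). If $\Lambda_\Gamma$ is dense, then every $p_\varphi$ is constant. So $\sigma^T\to\omega=\overline\omega$, which gives (d).
\end{proof}

\section{Hadamard spaces and mixing of the Ricks' measure}\label{mixing}

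Let $X$ be a proper Hadamard space and $\Gamma$ a discrete rank one group, that is, one containing two rank one isometries with disjoint fixed point sets. Then $\ganz$ is the visual compactification \cite[II.8.13]{BH} and rank one isometries are contracting \cite[Theorem~5.4]{BF}. So Theorem~A applies.

\begin{lemma}\label{lengths}
The length spectrum of $\Gamma$ is contained in $\Lambda_\Gamma$.
\end{lemma}

\begin{proof}
Let $\ell(g)>0$. Then $g^nz'$ converges in $\ganz$ for every $z'\in X$. This is clear for axial $g$, and follows from \cite{KM} in general. So
\[ d(z,g^{n+1}z')-d(z,g^nz')=\bs_{g^nz'}(g^{-1}z,z)\]
converges. Taking Ces\`aro averages shows that the limit is $\ell(g)$.
\end{proof}

We recall the weak Ricks' measure from \cite[Sections~2, 4 and 7]{Link}. A geodesic line has rank one if its parallel set has bounded cross section. Let $\partial\reg\subset\rand\times\rand$ be the set of pairs of end points of such lines. By Ballmann's lemma \cite[Lemma~III.3.1]{Bal} the set $\partial\reg$ is open. Moreover, each of its points has a neighborhood in $\ganz\times\ganz$ whose pairs are joined by geodesics, all of which meet one compact ball $B'$. On this neighborhood the Gromov product
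\[ (\xi|\eta)=\tfrac12\max_{z\in B'}\bigl(\bs_\xi(o,z)+\bs_\eta(o,z)\bigr)\]
is continuous. For $z\in X$ it is given by $2(\xi|z)=d(o,z)+\bs_\xi(o,z)$.

A rank one geodesic $v$ has Hopf coordinates $(v^-,v^+,\bs_{v^-}(v(0),o))$ in the space $[\reg]=\partial\reg\times\RR$. The group $\Gamma$ acts properly on $[\reg]$, and the geodesic flow $g^t$ translates the last coordinate. A $\delta$-dimensional conformal density is a $\Gamma$-equivariant family $(\mu_x)$ of non-zero finite measures on the limit set with $\d\mu_x/\d\mu_y(\xi)=\e^{\delta\bs_\xi(y,x)}$. It defines the invariant measure
\[ \d m=\e^{2\delta(\xi|\eta)}\,\d\mu_o(\xi)\,\d\mu_o(\eta)\,\d s\]
on $[\reg]$. This measure is non-zero, since the support of $\mu_o$ contains the fixed points of the rank one elements. The quotient measure $m_\Gamma$ is characterized by $m_\Gamma(\overline\varphi)=m(\varphi)$ for $\varphi\in C_c([\reg])$, where $\overline\varphi=\sum_\gamma\varphi\circ\gamma$.

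\begin{lemma}\label{product}
There is $\kappa\ge0$ such that $\nu_{x,y}=\kappa\,\mu_x\otimes\mu_y$ for all $x,y\in X$.
\end{lemma}

\begin{proof}
If $\Gamma$ is convergent, take $\kappa=0$. If $\Gamma$ is divergent, the conformal density is unique up to scaling. Indeed, by \cite[Theorem~1.5]{Cou1} any two are ergodic and mutually absolutely continuous on the reduced horoboundary, which here is $\rand$.

We have $d(x',\gamma y)=d(x,\gamma y)+\bs_{\gamma y}(x',x)$, and $\gamma^{-1}x'$ has the same limits in $\rand$ as $\gamma^{-1}x$. Since $\overline\omega$ is translation invariant, this gives $\d\nu_{x',y}=\e^{\delta\bs_\xi(x,x')}\d\nu_{x,y}$. Reindexing the sum $\sigma$ gives $\nu_{gx,y}=(g\times\mathrm{id})_*\nu_{x,y}$ for $g\in\Gamma$. So for every Borel set $D\subset\rand$ the family $x\mapsto\nu_{x,y}(\cdot\times D)$ is a multiple of $(\mu_x)$. Thus $\nu_{x,y}=\mu_x\otimes\mu'_y$ for some measures $\mu_y'$. The same argument in the second variable shows that $(\mu'_y)$ is a multiple of $(\mu_y)$.
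\end{proof}

Roblin \cite{Rob} deduces equidistribution from mixing. We run his computation in the opposite direction.

\begin{proposition}\label{correlation}
For $\varphi_1,\varphi_2\in C_c([\reg])$ there is $\Theta\in C_c(\ganz\times\ganz\times\RR)$ with $(\mu_o\otimes\mu_o\otimes\d t)(\Theta)=m(\varphi_1)m(\varphi_2)$ and
\[ \int\overline\varphi_1\cdot(\overline\varphi_2\circ g^T)\,\d m_\Gamma=\sigma_{o,o}^T(\Theta)+o(1)\qquad(T\to\infty).\]
\end{proposition}

\begin{proof}
Extend the $\varphi_i$ by zero. The left-hand side equals $\sum_\gamma\int\varphi_1(v)\varphi_2(\gamma^{-1}g^Tv)\,\d m(v)$. In the term of $\gamma$ we write $v=(\xi,\gamma\eta,s)$ and $t=|\gamma|-T$. By conformality this term is $\e^{-\delta|\gamma|}J(\gamma,t)$, where
\begin{multline*}
J(\gamma,t)=\int\varphi_1(\xi,\gamma\eta,s)\,\varphi_2\bigl(\gamma^{-1}\xi,\eta,s-t+2(\xi|\gamma o)\bigr)\\
\cdot\e^{2\delta(\xi|\gamma\eta)+2\delta(\gamma^{-1}o|\eta)}\,\d\mu_o(\xi)\,\d\mu_o(\eta)\,\d s .
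\end{multline*}
For $a,b\in\rand$ we define
\[ \Theta(a,b,t)=\int\varphi_1(\xi,a,s)\,\varphi_2\bigl(b,\eta,s-t+2(\xi|a)\bigr)\,\e^{2\delta(\xi|a)+2\delta(b|\eta)}\,\d\mu_o(\xi)\,\d\mu_o(\eta)\,\d s .\]
This function is continuous with compact support, and integrating first in $t$ shows that it has the required integral. We extend it to an element of $C_c(\ganz\times\ganz\times\RR)$.

Let $T$ be large. Where the integrand of $J$ does not vanish, a geodesic from $\xi$ to $\gamma\eta$ passes within bounded distance of $o$ and, at time $T$ later, of $\gamma o$. So $t$, $s$ and the integrand are uniformly bounded there. In view of the bound on slabs, it remains to show that $J(\gamma_k,t_k)\to\Theta(a,b,t)$ whenever $\gamma_ko\to a\in\rand$, $\gamma_k^{-1}o\to b\in\rand$ and $t_k\to t$. We check that the integrands converge pointwise.

Suppose that $(\xi,a)$ and $(b,\eta)$ belong to $\partial\reg$. By Ballmann's lemma the ray from $\gamma_k^{-1}o$ to $\eta$ passes within bounded distance of $o$. So the ray from $o$ to $\gamma_k\eta$ passes within bounded distance of $\gamma_ko$, and $\gamma_k\eta\to a$. Similarly $\gamma_k^{-1}\xi\to b$, and the integrands converge by continuity.

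Otherwise the integrand of $\Theta$ vanishes. If that of $J(\gamma_k,t_k)$ were non-zero along a subsequence, the geodesics above would again give $\gamma_k\eta\to a$ and $\gamma_k^{-1}\xi\to b$. As the $\varphi_i$ have compact support, both pairs would then belong to $\partial\reg$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $\Pi$ be the orthogonal projection of $L^2(m_\Gamma)$ onto the flow invariant functions. We average Proposition~\ref{correlation} over $T$. The mean ergodic theorem and Lemma~\ref{product} give
\[ \langle\overline\varphi_1,\Pi\overline\varphi_2\rangle=\kappa\,m_\Gamma(\overline\varphi_1)\,m_\Gamma(\overline\varphi_2).\]
So $\Pi\overline\varphi_2$ is the constant $\kappa\,m_\Gamma(\overline\varphi_2)$, and the functions $\overline\varphi_2$ are dense in $L^2(m_\Gamma)$. If $\kappa>0$, then $m_\Gamma$ is finite, and $\Pi1=1$ gives $\kappa=1/\Vert m_\Gamma\Vert$. If $\kappa=0$, then $\Pi=0$, so $m_\Gamma$ is infinite. In both cases $\nu_{x,y}=\mu_x\otimes\mu_y/\Vert m_\Gamma\Vert$.

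Under the hypotheses of (a), either $\Lambda_\Gamma$ is dense by Lemma~\ref{lengths}, or $\omega=0$. Hence $\sigma^T\to\nu_{x,y}\otimes\d t$ and $\nu^T_{x,y}\to\nu_{x,y}$. The correlations in Proposition~\ref{correlation} converge to $m(\varphi_1)m(\varphi_2)/\Vert m_\Gamma\Vert$, which by density is mixing. Part (b) follows from Lemma~\ref{lengths} and Theorem~A\,(c).
\end{proof}

\section{Asymptotic estimates for the orbit counting function}\label{counting}

All actions in this section are cocompact, so the second alternative of Theorem~A\,(a) holds by \cite[Theorem~B]{Yang}. We begin with the counterexample. It is a torus bundle over a graph in which following a geodesic turns the fiber by an amount proportional to the length.

\begin{proof}[Proof of Theorem~C]
Let $s_1,s_2,s_3$ be the generating involutions, and set $l_1=l_2=1$, $l_3=\sqrt2$. We define a metric graph $Y$ with vertex set $\Gamma\times\{1,2,3\}$. \emph{Triangle edges} of length $1$ join $(\gamma,i)$ to $(\gamma,j)$ for $i\neq j$, and \emph{bridges} of length $l_i$ join $(\gamma,i)$ to $(\gamma s_i,i)$. So $Y$ is a tree of triangles. The geodesic between two vertices alternates between the two types of edges, and every other edge path between them is longer by at least $1$.

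The elements $g=s_1s_2$ and $g=s_1s_3$ have translation lengths $4$ and $3+\sqrt2$. Since bridges disconnect $Y$, both satisfy $d_Y(z,g^{n+1}z')-d_Y(z,g^nz')=\ell(g)$ for large $n$. By Theorem~A\,(d) the counting function $N_Y$ for a vertex $v$ satisfies $N_Y(R)\sim c\,\e^{\delta R}$ with $c>0$.

Let $Z=\RR^2/\ZZ^2$ be the flat torus, whose diameter is less than $1$, and write $\Vert z\Vert$ for the distance to $0$. Fix $\alpha\in\RR^2$ of irrational slope with $0<|\alpha|<1$. To an edge $e$ we associate an isometric involution $r_e$ of $Z$:
\[ r_e(z)=-z+\alpha\ \text{ for a triangle edge},\qquad r_e(z)=-z-l_i\alpha\ \text{ for a bridge of length }l_i .\]
We place a copy of $Z$ over each vertex. For each edge $e$, of length $l_e$, we glue in $[0,l_e]\times Z$ with the $\ell^1$-metric, by the identity at one end and by $r_e$ at the other. Since $r_e$ is an involution, the resulting length space $X$ does not depend on the order of the two ends. So $\Gamma$ acts on $X$, properly and cocompactly. Distances in $X$ and in $Y$ differ by a bounded amount. Hence $X$ is hyperbolic, has the same critical exponent, and has the same non-arithmetic length spectrum.

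The distance from $(v,z)$ to $(v',z')$ is the minimum, over edge paths from $v$ to $v'$, of the length of the path plus the distance in $Z$ from $z'$ to the transport of $z$. The minimum is attained on the geodesic, because $\operatorname{diam}Z<1$. By induction, an alternating path of length $L$ transports $0$ to $L\alpha$ if it ends with a triangle edge, and to $-L\alpha$ if it ends with a bridge. For $x=(v,0)$ we obtain
\[ d(x,\gamma x)=\phi\bigl(d_Y(v,\gamma v)\bigr),\qquad\phi(L)=L+\Vert L\alpha\Vert .\]
As $|\alpha|<1$, the map $\phi$ is an increasing homeomorphism of $[0,\infty)$. Thus $N_\Gamma(\phi(L))=N_Y(L)$, and
\[ n(\phi(L))=c\,\e^{-\delta\Vert L\alpha\Vert}+o(1).\]

Suppose that $n(R+p)-n(R)\to0$ for some $p>0$. Choose $L_k\to\infty$ with $\Vert L_k\alpha\Vert\to0$, and define $L_k'$ by $\phi(L_k')=\phi(L_k)+p$. Then $\Vert L'_k\alpha\Vert\to0$, and so $L'_k-L_k\to p$. This gives $p\alpha\in\ZZ^2$, contrary to the choice of $\alpha$.
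\end{proof}

\begin{proof}[Proof of Theorem~D]
(a) Let $o$ be the identity vertex. For $b,b'$ ranging over the vertices at distance at most $1$ from $B$, the functions $d(b,h^nb')-|h^n|$ are bounded and integer valued. So one of them occurs for infinitely many $n$. We get $w,w'\in M$ with $|w'|>|w|\ge R_0$ and $d(b,w'b')=d(b,wb')+p$ for these vertices, where $p=|w'|-|w|\in\NN$. Taking $|w|$ large, this identity extends to all $b,b'\in B$. By \eqref{twogates} the sequences $h^kwh^k$ and $h^kw'h^k$ show that $p$ is a shift.

Let $\Sigma_n$ be the number of elements of length $n$. Apply Theorem~A to a function of $t$ alone, supported in $(-1,1)$ and equal to $1$ at $0$. It follows that $\e^{-\delta n}\Sigma_n$ converges along each residue class modulo $p$. The limits are at least $1$, because $\Sigma_{n+k}\le\Sigma_n\Sigma_k$ implies $\Sigma_n\ge\e^{\delta n}$.

(b) The space $X$ is Gromov hyperbolic, so all non-trivial elements of the deck group $\Gamma$ are contracting. We use the following theorem of M.~Morse \cite{Mor}. Every $g\neq1$ translates some minimizing geodesic line by $\ell(g)$; we call such a line a Morse axis. Every minimizing line at bounded distance from a Morse axis of $g$ is asymptotic, in each direction, to a Morse axis of $g$.

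We first show that $\ell=\ell(g)$ is a shift. Let $c_n$ be a minimizing segment from $z$ to $g^nz'$. These segments stay at bounded distance from a Morse axis. After translating their midpoints by powers of $g$, they subconverge to minimizing lines at bounded distance from it. By Morse's theorem there are therefore times $t_n$ with $d(c_n(t_n+\ell),gc_n(t_n))\to0$. Inserting or deleting one period at this place gives
\[ d(z,g^{n\pm1}z')\le d(z,g^nz')\pm\ell+o(1).\]
Hence $d(z,g^{n+1}z')-d(z,g^nz')\to\ell$.

Next we show that the length spectrum is non-arithmetic, adapting an argument of F.~Dal'Bo \cite{Dal}. Let $a,b$ be standard generators of the fundamental group of an embedded one-holed torus. Then so are $a$ and $a^nb$. Their fixed points at infinity are therefore linked, and their Morse axes cross at a point $z_n$. Rounding the corner at $z_n$ gives
\[ \ell(a^{n+1}b)\le d(a^{-1}z_n,a^nb\,z_n)<\ell(a)+\ell(a^nb).\]
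So $\ell(a^nb)-n\ell(a)$ is strictly decreasing. It is bounded below by hyperbolicity, because $a^nb\,o$ and $(a^nb)^{-1}o$ converge to distinct points of the Gromov boundary. Its successive differences are thus non-zero elements of $\Lambda_\Gamma$ which tend to zero.

By Theorem~A\,(d) the function $\e^{-\delta R}N_\Gamma(R)$ has a positive limit for all $x,y$. It is bounded uniformly for $y$ in a compact fundamental domain. Integrating over $y$ in this domain gives the claim.
\end{proof}

\end{document}
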